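\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\df}[1]{\textbf{\emph{#1}}}
\DeclareMathOperator{\metric}{d}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}

\title{Borel universality of some group automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quas and Soo showed that a toral automorphism contains a copy of every non-atomic ergodic system of smaller entropy. Later work embeds all invariant measures of a Borel system at once, but still discards a null set. We remove the null set for toral automorphisms of positive entropy, and for ergodic automorphisms of compact abelian groups that are not totally disconnected. This answers a question of Chandgotia and Unger, and shows that entropy classifies ergodic toral automorphisms up to Borel conjugacy off their periodic points. For an arbitrary system with almost weak specification, we show that the discarded set can be made negligible for any prescribed measure, invariant or not. An example shows that it cannot always be removed, which answers a question of Boyle.
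\end{abstract}

\maketitle

\section{Introduction}

A \df{Borel system} $(X,T)$ is a Borel automorphism $T$ of a standard Borel space $X$. It is \df{aperiodic} if it has no periodic points. Fix a compact metric space $(Y,\metric)$ and a homeomorphism $S\colon Y\to Y$. An \df{embedding} of $(X,T)$ into $(Y,S)$ is an injective Borel map $\Phi$, defined at every point of $X$, with $\Phi\circ T=S\circ\Phi$. We call $(X,T)$ \df{small} for $S$ if it is aperiodic and each of its ergodic invariant probability measures has entropy less than $\htop(S)$. We say that $S$ is \df{Borel universal} if every system that is small for $S$ embeds into it. It is \df{fully Borel universal} if, in addition, the embedding can be chosen to send any one prescribed ergodic measure to a measure with support $Y$.

Krieger's generator theorem \cite{Krieger} embeds a single ergodic measure of smaller entropy into a full shift, by a map defined almost everywhere. Lind and Thouvenot \cite{LT} treated hyperbolic toral automorphisms, and Quas and Soo \cite[Theorems 1 and 2]{QS} treated all toral automorphisms, in the same almost everywhere sense. Our first result is the version with no exceptional set.

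\begin{theorem}\label{toral}
Every toral automorphism of positive entropy is Borel universal.
\end{theorem}

Hochman \cite{H13,H19} proved that infinite mixing shifts of finite type are Borel universal. This does not reach the non-hyperbolic case: Lindenstrauss and Schmidt \cite{LS} showed that an irreducible non-hyperbolic ergodic toral automorphism admits no non-trivial continuous embedding of a Markov shift. Chandgotia and Unger \cite{CU} asked whether every Borel system without invariant probability measures embeds into every ergodic toral automorphism. According to \cite[Section 5.4]{Open}, it was not even known whether there is always an equivariant Borel map into the aperiodic points. Theorem \ref{toral} answers both questions affirmatively. We deduce it from a result on compact groups, in which ergodicity refers to Haar measure.

\begin{theorem}\label{group}
Let $Y$ be a compact metrizable abelian group that is not totally disconnected. Then every ergodic automorphism of $Y$ is fully Borel universal.
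\end{theorem}

The results of Quas and Soo come from a general theorem about specification. One says that $S$ has \df{almost weak specification} if for each $\e>0$ there is a non-decreasing \df{gap function} $L_\e\colon\{0,1,\dots\}\to\{1,2,\dots\}$, with $L_\e(n)=o(n)$, for which the following holds. Given $y_1,\dots,y_s\in Y$ and integer intervals $[a_i,b_i]$ with $a_i-b_{i-1}\ge L_\e(b_i-a_i)$ for $i\geq2$, some $y\in Y$ satisfies $\metric(S^ny,S^ny_i)\le\e$ for all $i$ and all $n\in[a_i,b_i]$. Dateyama \cite{Dateyama} established this property for ergodic automorphisms of compact metrizable abelian groups.

Theorem 7 of \cite{QS} embeds each non-atomic ergodic system of smaller entropy, with full support, when $S$ has almost weak specification, is asymptotically entropy expansive, and has the small boundary property. Burguet \cite{Burguet} and Chandgotia and Meyerovitch \cite{CM} removed the last two hypotheses. They also embed a whole Borel system, after discarding a set that has measure zero for all invariant probability measures. (The paper \cite{CM} covers $\Z^d$-actions too, and \cite{DWWZ} treats subshifts over amenable groups; we consider only $\Z$-actions.) Under the same single hypothesis we can discard less.

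\begin{theorem}\label{general}
Suppose that $S$ has almost weak specification and that $Y$ has at least two points. Let $(X,T)$ be small for $S$, and let $\nu$ be any Borel probability measure on $X$, not necessarily invariant. Then there is an invariant Borel set, of measure one for $\nu$ and for every invariant probability measure, that embeds into $(Y,S)$. The embedding can be chosen to send a prescribed ergodic measure to a measure with support $Y$.
\end{theorem}

Boyle \cite[last question]{Boyle} asked whether the non-generic points of an infinite mixing system with almost weak specification must be universal for Borel systems without invariant probability measures. The answer is no. The following example shows that the exceptional set in Theorem \ref{general} may have to be comeagre, and that the hypothesis on $Y$ in Theorem \ref{group} cannot be dropped.

\begin{theorem}\label{counter}
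Let $Y$ be the dual of the additive group of the field $\F_2(t)$, and let $S$ be dual to multiplication by $t$. Then $S$ is ergodic, has entropy $\log2$, and satisfies all three hypotheses of \cite[Theorem 7]{QS}. However, no non-meagre invariant Borel subset of the Thue--Morse subshift embeds into $(Y,S)$.
\end{theorem}

Several ideas in our proofs come from elsewhere. The study of a non-hyperbolic automorphism through the boundedness of sums in its neutral directions is due to Lindenstrauss and Schmidt \cite{LS}. The link between specification and the equation $b\circ T-S\circ b=a$ is due to Lind \cite{Lind78}. Borel constructions that use a restricted set of corrections at infinitely many scales appear in the work of Slutsky \cite{Slutsky} and of Marks and Unger \cite{MU}. The main new ingredient is a rounding theorem, Proposition \ref{rounding}, which needs no appeal to the Borel--Cantelli lemma.

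Section \ref{sec-null} collects the results that we quote. In Section \ref{sec-examples} we derive Theorem \ref{toral} and the classification by entropy, and prove Theorem \ref{counter}. Section \ref{sec-soft} reduces Theorems \ref{group} and \ref{general} to two propositions, which are proved in the remaining sections.

\section{Markers and null sets}\label{sec-null}

Let $(X,T)$ be a Borel system. An invariant Borel set is \df{null} if it carries no invariant probability measure, and \df{full} if its complement is null. The image of an embedding is Borel and its inverse is Borel, so embeddings take null sets to null sets, and preimages of null sets are null.

A Borel set $M$ has \df{bounded gaps} if, for some $\ell$, every orbit segment of length $\ell$ meets $M$. An \df{$M$-block} is an orbit segment that starts at a point of $M$ and stops just before the next one.

\begin{lemma}[see {\cite[Section 3.3]{H19}}]\label{markers}
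If $(X,T)$ is aperiodic and $N\ge1$, then there is a Borel set $M$ with bounded gaps such that every $M$-block has length $N$ or $N+1$.
\end{lemma}

We will also apply Lemma \ref{markers} to the first return map of a set with bounded gaps, which is again aperiodic.

\begin{theorem}[Hochman {\cite[Theorem 1.1 and the sentence following it]{H19}}]\label{hochman}
A Borel system with no invariant probability measure embeds into every infinite mixing shift of finite type.
\end{theorem}

\begin{theorem}[Burguet \cite{Burguet}; Chandgotia and Meyerovitch {\cite[Theorem 1.5]{CM}}]\label{bcm}
Let $S$ have almost weak specification.
\begin{enumerate}[(i)]
\item If $(X,T)$ is aperiodic and the supremum of the entropies of its invariant probability measures is less than $\htop(S)$, then some full subset of $X$ embeds into $(Y,S)$.
\item Every aperiodic ergodic probability-preserving system of entropy less than $\htop(S)$ is isomorphic to $S$ equipped with an invariant measure of support $Y$.
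\end{enumerate}
\end{theorem}

We need a routine combination of these two statements, in the manner of \cite{H13}. Suppose that countably many embeddings into $Y$ have disjoint invariant domains, and that no ergodic measure is carried by two of the images. Then the images meet in null sets, so after a null set is deleted the maps form a single embedding. We call this \df{gluing}. Recall also \cite{Var} that there is an invariant Borel map $x\mapsto\mu_x$, from a full set to the ergodic measures, such that $\mu_x=\mu$ holds $\mu$-a.e.\ for every ergodic $\mu$. Entropy is a Borel function of the measure.

\begin{corollary}\label{almost}
If $S$ has almost weak specification and $(X,T)$ is small for $S$, then some full subset of $X$ embeds into $(Y,S)$. The embedding can be chosen to send a prescribed ergodic measure $\mu$ to a measure with support $Y$.
\end{corollary}

\begin{proof}
We may assume that $\htop(S)>0$, since otherwise the empty set is full. Take $0=t_0<t_1<\cdots$ tending to $\htop(S)$. Apply Theorem \ref{bcm}(i) to each set $\{x:t_n\le h_{\mu_x}(T)<t_{n+1}\}$. Embeddings preserve entropy, so the resulting maps can be glued.

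For the second claim, let $\mu'$ be a measure with support $Y$ that is isomorphic to $\mu$. The first claim, applied to $X\times\{0,1\}$, gives two embeddings of full subsets of $X$ with disjoint images. One of these images has $\mu'$-measure zero. Restrict that embedding to $\{x:\mu_x\ne\mu\}$, and glue it to an isomorphism from $\mu$ to $\mu'$ defined on an invariant subset of $\{x:\mu_x=\mu\}$.
\end{proof}

In the setting of Theorem \ref{group}, the discarded set can always be put back.

\begin{theorem}\label{extension}
Let $(Y,S)$ be as in Theorem \ref{group} and let $(X,T)$ be aperiodic. Every embedding of a full subset of $X$ into $(Y,S)$ agrees on a full set with an embedding of $X$.
\end{theorem}

Theorem \ref{group} follows at once from Dateyama's theorem, Corollary \ref{almost} and Theorem \ref{extension}.

\section{Examples}\label{sec-examples}

\subsection{Toral automorphisms}

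We use Halmos's criterion \cite{Halmos}: an automorphism of a compact abelian group is ergodic exactly when no non-trivial character has a finite orbit. On a torus, this says that no eigenvalue is a root of unity.

\begin{proof}[Proof of Theorem \ref{toral}]
Let $A$ be the matrix of the automorphism. Delete all cyclotomic factors from its characteristic polynomial, and call the result $g$. The entropy is the sum of $\log|\lambda|$ over the eigenvalues with $|\lambda|>1$, so $g$ is not constant. The rational subspace $\ker g(A)$ projects to an invariant subtorus of positive dimension. The restriction to this subtorus has characteristic polynomial $g$, so it is ergodic and has the same entropy. Theorem \ref{group} applies to it.
\end{proof}

The entropy assumption excludes examples such as the identity, into which no non-empty aperiodic system embeds.

\subsection{Classification by entropy}

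Two Borel systems are \df{Borel conjugate} if there is a bijective embedding of one into the other.

\begin{corollary}\label{classify}
Let $S$ and $S'$ be automorphisms as in Theorem \ref{group}, both of finite entropy.
\begin{enumerate}[(a)]
\item An aperiodic Borel system embeds into $S$ if and only if all its ergodic measures have entropy less than $\htop(S)$, apart from at most one that is Bernoulli of entropy $\htop(S)$.
\item The restrictions of $S$ and $S'$ to their aperiodic points are Borel conjugate if and only if $\htop(S)=\htop(S')$.
\item Two ergodic toral automorphisms are Borel conjugate if and only if they have the same number of periodic points of each period.
\end{enumerate}
\end{corollary}

\begin{proof}
Haar measure is the unique measure of maximal entropy \cite{Berg}, and it is Bernoulli \cite{Katznelson,Lind77,MT}. This gives necessity in (a) and (b). For sufficiency in (a), by Theorem \ref{group} we may suppose that there is an exceptional measure $\mu$. Ornstein's theorem \cite{Ornstein} gives an isomorphism from $\mu$ to Haar measure. Glue it to an embedding of the small system $\{x:\mu_x\neq\mu\}$, and apply Theorem \ref{extension}.

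If the entropies are equal, then by (a) each aperiodic part embeds into the other. The Cantor--Bernstein construction is Borel and equivariant, so (b) follows.

For (c), the $n$th power of an ergodic toral automorphism has $\prod_i|\lambda_i^n-1|$ fixed points, where the $\lambda_i$ are the eigenvalues. The powers of each eigenvalue of modulus one are equidistributed on the circle, so along some sequence of $n$ they all stay away from $1$. Hence the upper exponential growth rate of this product is the entropy. Equal counts therefore give a conjugacy of the aperiodic parts by (b), and we extend it by matching periodic orbits. The converse is clear.
\end{proof}

\subsection{A non-example}

The next proof uses the continuity of Borel maps on comeagre sets. This is a familiar source of obstructions in Borel combinatorics; see for instance \cite{GJKS}.

\begin{proof}[Proof of Theorem \ref{counter}]
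Halmos's criterion gives ergodicity, so $S$ is mixing and has almost weak specification. The field $\F_2(t)$ is an increasing union of modules $g^{-1}\F_2[t^{\pm1}]$. Thus $S$ is an inverse limit of full $2$-shifts and has entropy $\log2$. Group automorphisms of finite entropy are asymptotically entropy expansive \cite[Example 7.1]{Mis}. The small boundary property holds because $Y$ has arbitrarily fine clopen partitions.

Let $(X,T)$ be the subshift of the substitution $\vartheta\colon0\mapsto01,\ 1\mapsto10$, and let $\bar x$ be obtained from $x$ by exchanging $0$ and $1$. We use the following standard facts \cite{Queffelec}. The system is minimal, aperiodic and of zero entropy. The map $\vartheta^m$ is a homeomorphism of $X$ onto a clopen subset, it commutes with $x\mapsto\bar x$, and $\vartheta^mT=T^{2^m}\vartheta^m$. Every word of $X$ occurs in some $\vartheta^m(0)$. Hence every non-empty open set contains a set $T^r\vartheta^m[0]$ with $0\le r<2^m$, where $[w]$ is the set of points that read $w$ from coordinate $0$.

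Suppose that $\Phi$ embeds a non-meagre invariant Borel set. This set is comeagre by minimality. So $\Phi$ is defined and continuous on a dense $G_\delta$ set $G$ that is invariant under $T$ and $x\mapsto\bar x$ \cite[8.38 and 8.46]{Kechris}. View each $\Phi(x)$ as an additive map $\F_2(t)\to\F_2$, so that $\Phi(Tx)(\xi)=\Phi(x)(t\xi)$.

By injectivity there are $x^*\in G$ and $\xi$ with $\Phi(x^*)(\xi)\ne\Phi(\overline{x^*})(\xi)$. By continuity, both values persist on neighbourhoods. So there are $m$, $r$ and $\beta\in\F_2$ such that
\[
\Phi(T^r\vartheta^mx)(\xi)=\beta+x_0\qquad\text{for all }x\in G':=(\vartheta^m)^{-1}G.
\]
The set $G'$ is invariant and comeagre. Put $\xi'=\xi/(1+t^{2^m}+t^{2^{m+1}})$ and $\varphi(x)=\beta+\Phi(T^r\vartheta^mx)(\xi')$. Then $\varphi$ is continuous on $G'$, and $\varphi(x)+\varphi(Tx)+\varphi(T^2x)=x_0$. Take $\omega\in\F_4$ with $\omega^2+\omega+1=0$. The function $u=\varphi\circ T+\omega^2\varphi$ satisfies
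\begin{equation}\label{tm}
u(Tx)=\omega u(x)+x_0\qquad(x\in G').
\end{equation}

By continuity, $u$ is constant on $G'\cap T^s\vartheta^n[0]$ for some $n$ and $0\le s<2^n$. Running \eqref{tm} backwards shows that $u$ has a constant value $a$ on $G'\cap\vartheta^n[0]$. Let $F_0$ and $F_1$ be the affine maps of $\F_4$ obtained by iterating \eqref{tm} along the words $\vartheta^n(0)$ and $\vartheta^n(1)$. The open sets $\vartheta^n[00]$ and $\vartheta^n[010]$ are non-empty, so they meet $G'$. This gives $F_0(a)=a$ and $F_1(F_0(a))=a$, whence $F_0(a)=F_1(a)$. But the two words differ in every position, so
\[
F_0(a)-F_1(a)=1+\omega+\dots+\omega^{2^n-1}.
\]
This is not zero, because $3$ does not divide $2^n$.
\end{proof}

The Thue--Morse subshift is uniquely ergodic, so it contains an invariant dense $G_\delta$ set of measure zero. This is a system without invariant probability measures that does not embed into $(Y,S)$, which settles Boyle's question.

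\section{Reduction to two propositions}\label{sec-soft}

\subsection{Basic idea}

Theorem \ref{hochman} reduces Theorem \ref{extension} to embedding the aperiodic points of certain shifts of finite type, whose entropy may be as small as we like. For this we must shadow pseudo-orbits by a rule that is Borel, equivariant and defined everywhere.

On a torus, the errors of a pseudo-orbit in the expanding and contracting directions are absorbed by geometric series. In a neutral direction, with eigenvalue $\lambda$, they accumulate. We may change the errors by lattice vectors, but only by vectors from a finite set. The key observation is that one correction, made with opposite signs at times $p$ apart, has its net effect multiplied by $1-\lambda^{-p}$. This factor can be made small, and it is never zero. By iterating, we obtain adjustments of every order of smallness. Each site serves at most one order, so no correction is ever revised.

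\subsection{The propositions}

\begin{proposition}\label{copies}
Let $(Y,S)$ be as in Theorem \ref{group}. There are infinite mixing shifts of finite type $\Sigma_1,\Sigma_2,\dots$ whose sets of aperiodic points embed into $(Y,S)$ with pairwise disjoint images.
\end{proposition}

The second proposition extends Krengel's generator theorem \cite{Krengel}, in which the target is the full $2$-shift. It applies to ergodic transformations preserving an infinite $\sigma$-finite measure and to those of type III, with no condition on entropy.

\begin{proposition}\label{nonsingular}
Suppose that $S$ has almost weak specification and that $Y$ has at least two points. Let $\nu$ be a quasi-invariant probability measure for a Borel system $(X,T)$, and suppose that no invariant probability measure is absolutely continuous with respect to $\nu$. Then some invariant Borel set of $\nu$-measure one embeds into $(Y,S)$.
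\end{proposition}

\begin{proof}[Proof of Theorem \ref{extension}]
This is the argument that Hochman \cite{H19} uses to make images disjoint. Let $\Phi_0$ embed the full set $X_0$. Let $Y_1,Y_2,\dots$ be the images in Proposition \ref{copies}. By Theorem \ref{hochman}, every null system embeds into every $Y_i$.

Put $X_1=X\setminus X_0$. Given the null set $X_i$, choose an embedding $\Phi_i\colon X_i\to Y_i$ and put $X_{i+1}=\Phi_0^{-1}(\Phi_i(X_i))$, which is again null. The sets $X_1,X_2,\dots$ are disjoint, because the $Y_i$ are. Use $\Phi_i$ on $X_i$ for $i\ge1$, and $\Phi_0$ on the rest of $X$. The resulting map is injective, since $\Phi_0(x)\in\Phi_i(X_i)$ forces $x\in X_{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Replacing $\nu$ by $\frac13\sum_{n\in\Z}2^{-|n|}T^n_*\nu$, we may assume that it is quasi-invariant. Let $\Phi_0\colon X_0\to Y$ be given by Corollary \ref{almost}. Countable unions of null sets are null, so there is a null set $X_1\supset X\setminus X_0$ whose $\nu$-measure is maximal among all null sets. Proposition \ref{nonsingular} gives an embedding $\Phi_1$ of an invariant set $X_1'\subset X_1$ with $\nu(X_1\setminus X_1')=0$; if $\nu(X_1)=0$, take $X_1'=\emptyset$. The set
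\[
X_2=\{x\in X\setminus X_1:\Phi_0(x)\in\Phi_1(X_1')\}
\]
is null, so $\nu(X_2)=0$ by maximality. Use $\Phi_1$ on $X_1'$ and $\Phi_0$ on $X\setminus(X_1\cup X_2)$.
\end{proof}

\section{Rounding in the neutral directions}\label{sec-round}

In this section and the next, $\K$ is a number field of degree $d$, with ring of integers $\OO$, and $\lambda\in\K^\times$ is not a root of unity. For a place $v$ we write $\K_v$ for the completion and $|\cdot|_v$ for its absolute value, which is the usual modulus when $v$ is archimedean. For finite $v$, the valuation ring is $\OO_v$. We refer to \cite[Chapters II and XV]{CF} for the facts about number fields that we use.

Call $v$ \df{neutral} if $|\lambda|_v=1$. The other places form a finite set, which is non-empty by Kronecker's theorem. Let $v_1,v_2,\dots$ be the finite neutral places, and define the ring
\[
V=V_\infty\times V_f,\qquad V_\infty=\prod_{v\text{ neutral, archimedean}}\K_v,\qquad V_f=\prod_i\OO_{v_i}.
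\]
Let $\Gamma$ be the ring of those elements of $\K$ that lie in every $\OO_{v_i}$, embedded diagonally in $V$. It contains $\OO$ and $\lambda^{\pm1}$. Since at least one place has been omitted, the strong approximation theorem shows that $\Gamma$ is dense in $V$. By the Chinese remainder theorem, $\OO$ projects densely to $V_f$. Any $\Q$-basis of $\K$ projects to a spanning set of the real vector space $V_\infty$.

For $z=(z_\infty,z_f)\in V$, put
\[
\|z_\infty\|=\max_v|z_v|_v,\qquad\|z_f\|=\max_i|z_{v_i}|_{v_i}/i,\qquad\|z\|=\max(\|z_\infty\|,\|z_f\|).
\]
This defines a translation-invariant metric for the product topology. Its closed balls are compact, and it is an ultrametric on $V_f$. We have $\|1\|\le1$ and
\begin{equation}\label{norm}
\|\lambda z\|=\|z\|,\qquad\|zz'\|\le\|z\|\max(1,\|z'\|),\qquad\|(zz')_f\|\le\|z_f\|.
\end{equation}
A non-zero $\xi\in\Gamma$ is a unit at all but finitely many $v_i$, so $\xi V$ is an open and closed subgroup of $V$.

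Fix a $\Z$-basis $\omega_1,\dots,\omega_d$ of $\OO$, and set
\[
E=\{0,\pm\omega_1,\dots,\pm\omega_d\},\qquad c=\max(1,\|\omega_1\|,\dots,\|\omega_d\|),\qquad C=2dc+4.
\]
Let $Q(\theta)$ be the least number of sets of diameter less than $\theta$ that cover the closed unit ball of $V$. All powers of $\lambda$ lie in this ball, so the pigeonhole principle gives the following.

\begin{lemma}[Pairs]\label{pairs}
Suppose that more than $sQ(\theta)$ integers each carry one of $s$ labels. Then two of them, $n<n+p$, have the same label and satisfy $\|1-\lambda^{-p}\|<\theta$.
\end{lemma}

We also use the Steinitz lemma \cite{GS}: in a real normed space of dimension at most $d$, vectors of norm at most $r$ with sum zero can be ordered so that all partial sums have norm at most $dr$.

\begin{lemma}[Steering]\label{steer}
Let $0<\eta\le\e\le1$ and $\ell\ge1$. Let $\Xi$ be a finite set of non-zero elements of $\Gamma$ of norm at most $\e$. Then there is an $N$ with the following property. Suppose that $O\subset\Z$ meets every interval of $\ell$ integers, that $\xi_n\in\Xi$ for $n\in O$, and that $z\in\bigcap_{\xi\in\Xi}\xi V$ has $\|z\|\le\e$. Then one can choose $e_n\in E$, for $n\in O\cap[0,N)$, so that the sums
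\[
z_i=z+\sum_{n\in O\cap[0,i)}\lambda^{-n}\xi_ne_n
\]
satisfy $\|z_i\|\le C\e$ for $0\le i\le N$, and $\|z_N\|\le\eta$.
\end{lemma}

\begin{proof}
Put $\theta=\eta/(4dc)$ and $P=(|\Xi|Q(\theta)+1)\ell$. A \emph{type} is a pair $(\xi,p)$ with $\xi\in\Xi$, $1\le p<P$ and $\|1-\lambda^{-p}\|<\theta$. By Lemma \ref{pairs}, every interval of $P$ integers contains points $n,n+p\in O$ such that $\xi_n=\xi_{n+p}=\xi$ and $(\xi,p)$ is a type.

Fix a type and let $\mathcal A=\xi E\cup\lambda^{-p}\xi E$. We first show that any $y=\xi w\in\xi V$ can be brought to norm less than $\eta/2$ by adding elements of $\mathcal A$. Choose $\alpha\in\OO$ with $\|(w+\alpha)_f\|<\theta$. The elements $(1-\lambda^{-p})\omega_i$ have norm at most $c\theta$. They form a basis of $\K$, because $\lambda$ is not a root of unity, and so they span $V_\infty$. Rounding real coefficients to integers gives $\beta\in\OO$ such that
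\[
w'=w+\alpha+(1-\lambda^{-p})\beta
\]
has $\|w'_\infty\|\le dc\theta$. Also $\|w'_f\|<\theta$, by \eqref{norm} and the ultrametric inequality. Thus $\|\xi w'\|\le\eta/4$, and $\xi w'-y$ is a sum of elements of $\mathcal A$.

The set $\{y\in\xi V:\|y\|\le\e\}$ is compact, there are finitely many types, and $0\in\mathcal A$. Hence there is a single $m\geq1$ such that, for every type and every $y$ in this set, some $a_1,\dots,a_m\in\mathcal A$ satisfy
\begin{equation}\label{hit}
\|y+a_1+\dots+a_m\|<\eta/2.
\end{equation}
Each $a_i$ has norm at most $c\e$, and $s=\sum a_i$ has norm at most $2\e$. Apply the Steinitz lemma to the vectors $(a_i)_\infty-s_\infty/m$, and use the ultrametric inequality in $V_f$. After reordering, we get
\begin{equation}\label{path}
\|y+a_1+\dots+a_i\|\le(2dc+3)\e\qquad(0\le i\le m).
\end{equation}

Let $\theta'=\eta/(2mc)$, let $\tau$ be the number of types, and put $N=Pm\tau Q(\theta')$. Divide $[0,N)$ into intervals of length $P$ and select a pair in each. Some $m$ of these pairs, say $(n_i,n_i+p)$ with $n_1<\dots<n_m$, have a common type $(\xi,p)$ and satisfy $\|\lambda^{-n_i}-\lambda^{-n_1}\|<\theta'$. Choose $a_1,\dots,a_m$ as above for $y=\lambda^{n_1}z$. For each $i$, either write $a_i=\xi e$ and set $e_{n_i}=e$, or write $a_i=\lambda^{-p}\xi e$ and set $e_{n_i+p}=e$. Let all other $e_n$ be zero. The $i$th pair then contributes $\lambda^{-n_i}a_i$, which is within $c\theta'=\eta/(2m)$ of $\lambda^{-n_1}a_i$. The lemma follows from \eqref{hit} and \eqref{path}.
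\end{proof}

For a Borel system $(X,T)$ and $u\colon X\to V$, write $\partial u=u\circ T-\lambda u$. It matters in the next statement that $F$ does not depend on $B$.

\begin{proposition}[Rounding]\label{rounding}
For all $\e,r>0$ there is a finite set $F\subset\Gamma$ with the following property. Let $(X,T)$ be aperiodic, let $B\subset X$ have bounded gaps, and let $g\colon X\to V$ be a Borel map that vanishes off $B$ and satisfies $\|g\|\le r$. Then there are Borel maps $\gamma\colon X\to F$ and $u\colon X\to V$ such that $\gamma$ vanishes off $B$, and
\[
\partial u=g+\gamma,\qquad\|u\|\le\e
\]
at every point of $X$.
\end{proposition}

\begin{proof}
Choose $0<\e_0\le1$ with $(1+2C+2c)\e_0\le\e$, and put $\e_j=2^{-j}\e_0$. By Lemma \ref{pairs} there is a non-zero $\xi_0\in\Gamma$ with $\|\xi_0\|\le\e_0$. Choose $0<\delta_0\le\e_0$ so that $\xi_0V$ contains the closed ball of radius $\delta_0$. Let $F'\subset\Gamma$ be a finite set containing $0$ such that every point of norm at most $r+\delta_0$ is within $\delta_0/2$ of $-F'$. We will show that $F=F'+\xi_0E$ works.

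Each choice below is made from a finite list, and we always take the first admissible option in a fixed order. This keeps all sets and maps Borel. Functions are extended by zero outside their domains.

\smallskip\noindent\emph{Step 1: the sites.}
We construct sets $B=B_0\supset B_1\supset\cdots$ with bounded gaps. We also construct maps $\xi_j\colon B_j\to\Xi_j$, where $\Xi_j$ is a finite set of non-zero elements of $\Gamma$ of norm at most $\e_j$. The first map is the constant $\xi_0$, and $\Xi_0=\{\xi_0\}$.

Given $B_j$, apply Lemma \ref{markers} to its first return map. This cuts $B_j$ into runs of $n$ or $n+1$ consecutive visits, where $n=|\Xi_j|Q(\e_{j+1})+2$. Let $O_j$ consist of the first point of each run. Among the other points of each run, use Lemma \ref{pairs} to select one pair $x,T^px$ with $p\ge1$,
\[
\xi_j(x)=\xi_j(T^px)\quad\text{and}\quad\|1-\lambda^{-p}\|<\e_{j+1}.
\]
Put $x$ in $B_{j+1}$, and define $p_j(x)=p$ and $\xi_{j+1}(x)=(1-\lambda^{-p})\xi_j(x)$. The function $p_j$ is bounded, so $\xi_{j+1}$ takes finitely many values. These are non-zero and have norm at most $\e_{j+1}$. Both $O_j$ and $B_{j+1}$ have bounded gaps.

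Choose $\delta_0\ge\delta_1\ge\cdots$ with $0<\delta_j\le\e_j$ such that the closed ball of radius $\delta_j$ lies in $\xi V$ for all $\xi\in\Xi_j$. Let $N_j$ be given by Lemma \ref{steer} for $\Xi_j$, $\e_j$, $\eta=\delta_{j+1}/2$ and the bound on the gaps of $O_j$. Finally, use Lemma \ref{markers} to choose sets $M_0\supset M_1\supset\cdots$ with bounded gaps such that every $M_j$-block has length at least $N_j$.

\smallskip\noindent\emph{Step 2: passing the error upwards.}
Suppose that $M$ has bounded gaps and $f\colon X\to V$. For an $M$-block $x,Tx,\dots,T^{q-1}x$, form the \emph{running sums}
\[
s_i=\sum_{0\le n<i}\lambda^{-n}f(T^nx),\qquad 0\le i\le q,
\]
and set $u(T^ix)=\lambda^{i-1}s_i$ for $1\le i\le q$. This defines $u$ on $X$, and a direct computation gives
\begin{equation}\label{integrate}
\partial u=f-\lambda u\mathbf 1_M.
\end{equation}
The values of $\|u\|$ are the norms of running sums. On $M$, they are the norms of the final sums $s_q$.

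Go through each $M_0$-block from left to right, and at each point of $B$ choose $\gamma'\in F'$ so that the running sums of $g+\gamma'$ keep norm at most $\delta_0/2$. This is possible by the choice of $F'$. By \eqref{integrate} we obtain $u_{-1}$, and $g_0$ vanishing off $M_0$, with
\begin{equation}\label{first}
\partial u_{-1}=g+\gamma'-g_0,\qquad\|u_{-1}\|\le\e_0,\qquad\|g_0\|\le\delta_0/2.
\end{equation}

Now suppose that $g_j$ vanishes off $M_j$ and $\|g_j\|\le\delta_j/2$. We define $a_j\colon O_j\to E$ so as to control the running sums $s_i$ of $g_j+\xi_ja_j$ on each $M_{j+1}$-block. Let $x$ be the first point of such a block, and treat the $M_j$-blocks inside it from left to right. Suppose that the next one starts at $T^ix$ and that $\|s_i\|\le\delta_{j+1}/2$, as is the case for $i=0$. Then $z=\lambda^is_i+g_j(T^ix)$ has norm at most $\delta_j$. So Lemma \ref{steer} applies to $z$, with $O=\{n:T^{i+n}x\in O_j\}$. Use it to define $a_j$ at the points of $O_j$ among the first $N_j$ points of this $M_j$-block, and put $a_j=0$ on the rest of the block. The running sums have norm at most $C\e_j$ throughout this $M_j$-block, and at most $\delta_{j+1}/2$ at its end, so we can continue. By \eqref{integrate} we obtain $u_j$, and $g_{j+1}$ vanishing off $M_{j+1}$, with
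\begin{equation}\label{up}
\partial u_j=g_j+\xi_ja_j-g_{j+1},\qquad\|u_j\|\le C\e_j,\qquad\|g_{j+1}\|\le\delta_{j+1}/2.
\end{equation}

\smallskip\noindent\emph{Step 3: passing the corrections downwards.}
We claim that there are Borel maps $e_j\colon B_j\to E$ such that
\begin{itemize}
\item $e_j=a_j$ on $O_j$;
\item $e_j(x)=e_{j+1}(x)$ and $e_j(T^{p_j(x)}x)=-e_{j+1}(x)$ for $x\in B_{j+1}$;
\item $e_j=0$ at all other points.
\end{itemize}
These three cases are disjoint. The second rule refers the value at a point of level $j$ to a single point of level $j+1$. Starting from any point, follow these references. If they stop, then the first or the third rule determines the value. If they never stop, assign the value $0$. This assignment satisfies all three rules.

For $x\in B_{j+1}$ and $p=p_j(x)$, put
\[
w_j(T^ix)=\lambda^{i-1-p}\xi_j(x)e_{j+1}(x)\qquad(1\le i\le p).
\]
Different pairs lie in different runs, so these orbit segments are disjoint. The function $\partial w_j$ equals $\lambda^{-p}\xi_j(x)e_{j+1}(x)$ at $x$, equals $-\xi_j(x)e_{j+1}(x)$ at $T^px$, and vanishes away from the pairs. By the definition of $\xi_{j+1}$, this says that
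\begin{equation}\label{down}
\partial w_j=\xi_je_j-\xi_ja_j-\xi_{j+1}e_{j+1},\qquad\|w_j\|\le c\e_j.
\end{equation}

Adding \eqref{first}, \eqref{up} and \eqref{down} gives
\[
\partial\Big(u_{-1}+\sum_{j<J}(u_j+w_j)\Big)=g+\gamma'+\xi_0e_0-g_J-\xi_Je_J.
\]
As $J\to\infty$, the sum converges uniformly to a Borel map $u$ with $\|u\|\le\e$, and the last two terms tend uniformly to zero. Take $\gamma=\gamma'+\xi_0e_0$.
\end{proof}

\section{Borel specification}\label{sec-spec}

Let $Y_\K$ be the adele ring of $\K$ modulo $\K$. This is a compact connected group. It is the dual of the discrete group $\K$, and multiplication by $\lambda$ on $Y_\K$ is dual to multiplication by $\lambda$ on $\K$.

\begin{proposition}[Interpolation]\label{interp}
For every neighbourhood $U$ of $0$ in $Y_\K$ there is an integer $L\geq1$ with the following property. Let $(X,T)$ be aperiodic, let $B\subset X$ have bounded gaps, and let $a\colon X\to Y_\K$ be a Borel map that vanishes off $B$. Then there is a Borel map $b\colon X\to Y_\K$ with
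\[
b\circ T-\lambda b=a
\]
everywhere, such that $b(x)\in U$ whenever $T^nx\notin B$ for all $|n|\le L$.
\end{proposition}

Taking $B=X$, we see that the equation has a Borel solution for every Borel map $a$. For this group, that is an everywhere defined form of the splitting theorem of Lind \cite{Lind77,Lind78}.

\begin{proof}
Let $H$ be the product of the $\K_v$ over the non-neutral places. Then $H\times V$ is an open subgroup of the adeles. By strong approximation, the natural map $q\colon H\times V\to Y_\K$ is onto, and its kernel is the diagonal copy of $\Gamma$. Since $q$ is open and $Y_\K$ is compact, $q$ has a Borel section with relatively compact range that sends $0$ to $0$. Fix such a section, and use it to lift $a$ to a map $(g_H,g)$. This map vanishes off $B$, and it is bounded independently of $a$.

Choose $\e$ so that $q(y,z)\in U$ whenever $\|z\|\le\e$ and all $|y_v|_v\le\e$. Proposition \ref{rounding} provides $\gamma$ and $u$ with $\partial u=g+\gamma$ and $\|u\|\le\e$. The map $f=g_H+\gamma\colon X\to H$ vanishes off $B$, and it has a bound that does not depend on $X$, $B$ or $a$. Define $u_H\colon X\to H$ by
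\[
u_H(x)_v=\begin{cases}\displaystyle\sum_{n\ge1}\lambda^{n-1}f(T^{-n}x)_v&\text{if }|\lambda|_v<1,\\[3ex]
\displaystyle-\sum_{n\ge0}\lambda^{-n-1}f(T^nx)_v&\text{if }|\lambda|_v>1.\end{cases}
\]
Then $u_H\circ T-\lambda u_H=f$. As $q$ annihilates $\Gamma$, the map $b=q(u_H,u)$ solves the equation. If $T^nx\notin B$ for $|n|\le L$, then only geometric tails remain in these series. They are at most $\e$ once $L$ is large.
\end{proof}

\begin{lemma}\label{code}
Let $\chi_1\colon Y_\K\to\T=\R/\Z$ be a non-trivial character. There are infinite mixing shifts of finite type $\Sigma_1,\Sigma_2,\dots$ with the following property. If $(X,T)$ is the disjoint union of their sets of aperiodic points, then there is an equivariant Borel map $\Phi_1\colon X\to Y_\K$ such that the sequence $(\chi_1(\Phi_1(T^nx)))_{n\in\Z}$ determines $x$.
\end{lemma}

\begin{proof}
Let $L$ be given by Proposition \ref{interp} for $U=\chi_1^{-1}((-\frac18,\frac18))$. Put $K=2L+2$ and $N_i=10^iK$. Let $\Sigma_i\subset\{0,1\}^\Z$ consist of the sequences that have infinitely many $1$s in both directions, with consecutive $1$s at distance $N_i$ or $2N_i+1$. These two numbers are coprime, so $\Sigma_i$ is an infinite mixing shift of finite type.

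As $Y_\K$ is connected, there is a point $y_*$ with $\chi_1(y_*)=\frac12$. On the aperiodic points of $\Sigma_i$, put $\psi(x)=\lambda^ny_*$ if $x_{-n}=1$ for some $|n|\le L+1$, and put $\psi(x)=0$ otherwise. Then $a=\psi\circ T-\lambda\psi$ vanishes off the set
\[
B=\{x:x_{-L-1}=1\text{ or }x_{L+2}=1\},
\]
which has bounded gaps. With $b$ as in Proposition \ref{interp}, the map $\Phi_1=\psi-b$ is equivariant. If $x_0=1$, then $\Phi_1(x)\in y_*+U$. If $x$ has no $1$ in $[-K,K]$, then $\Phi_1(x)\in U$. Hence the set
\[
D(x)=\{n:\chi_1(\Phi_1(T^nx))\notin(-\tfrac14,\tfrac14)\}
\]
contains the position of every $1$ of $x$, and each of its elements is within $K$ of such a position.

Suppose that $x,x'\in X$ and $D(x)=D(x')$. Then every $1$ of either sequence is within $K$ of a unique $1$ of the other. So corresponding distances between consecutive $1$s differ by at most $2K$. Distinct numbers in the list $N_1,2N_1+1,N_2,\dots$ differ by more than $2K$, so corresponding distances are equal. Thus $x'=T^sx$ with $|s|\le K$, and $D(x)=D(x)-s$. The set $D(x)$ is non-empty and omits an interval of more than $K$ integers. Therefore $s=0$.
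\end{proof}

\begin{proof}[Proof of Proposition \ref{copies}]
Write the character group $\widehat Y$ additively, and let $t$ act on it by composition with $S$. Since $Y$ is not totally disconnected, $\widehat Y$ is not a torsion group. So $W=\widehat Y\otimes\Q$ is a non-zero module over the principal ideal domain $\Lambda=\Q[t^{\pm1}]$.

We claim that there are $\chi\in\widehat Y$ and an irreducible $f\in\Lambda$, dividing no $t^n-1$ with $n\geq1$, such that the annihilator of $\chi\otimes1$ is contained in $(f)$. If $W$ is torsion-free, take any $\chi$ of infinite order and $f=t-2$. Otherwise, some element of $W$ has annihilator $(f)$ with $f$ irreducible, and an integer multiple of it has the form $\chi\otimes1$. If $f$ divided $t^n-1$, then $(t^n-1)m\chi=0$ for some $m\geq1$. The non-trivial character $m\chi$ would then have a finite orbit, contrary to ergodicity.

Let $\K=\Lambda/(f)$, and let $\lambda$ be the class of $t$. It is non-zero and is not a root of unity. Put $I_n=f^{-n}\Lambda/\Lambda$ and $I=\bigcup_nI_n$. The $\Lambda$-module $I$ is divisible, and hence injective. So the homomorphism $\Lambda(\chi\otimes1)\to I_1$ that sends $\chi\otimes1$ to $1/f$ extends to $W\to I$. Dualizing the composition $\widehat Y\to W\to I$, we get a continuous equivariant map
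\[
\pi\colon\widehat I=\varprojlim\widehat I_n\to Y.
\]
We have $\widehat I_1=Y_\K$. The character $\chi\circ\pi$ is the projection to $\widehat I_1$ followed by the non-trivial character $\chi_1$ of evaluation at $1/f$.

Let $X$ and $\Phi_1\colon X\to\widehat I_1$ be given by Lemma \ref{code}. We lift $\Phi_1$ through the inverse system, writing $S_n$ for the automorphism of $\widehat I_n$. Given an equivariant Borel map $\Phi_n\colon X\to\widehat I_n$, choose any Borel lift $\Psi\colon X\to\widehat I_{n+1}$. Then $a=\Psi\circ T-S_{n+1}\Psi$ takes values in the kernel of $\widehat I_{n+1}\to\widehat I_n$. This kernel is dual to $I_{n+1}/I_n\cong\K$, so it is $Y_\K$ with multiplication by $\lambda$. Proposition \ref{interp}, with $B=X$, gives a Borel map $b$ into the kernel with $b\circ T-S_{n+1}b=a$. Thus $\Phi_{n+1}=\Psi-b$ is an equivariant lift of $\Phi_n$.

The map $\Phi=\pi\circ(\Phi_n)_{n\ge1}$ from $X$ to $Y$ is Borel and equivariant. It satisfies $\chi\circ\Phi=\chi_1\circ\Phi_1$, so it is injective by Lemma \ref{code}.
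\end{proof}

\section{Proof of Proposition \ref{nonsingular}}

We use successive approximation, as in \cite{Burguet,CM}. The information to be stored is carried by sets of density zero, as in \cite{Krengel} and \cite[Section 1.4]{H19}. At each scale we store it in a label that can still be located when the specification gaps are filled arbitrarily.

The periodic points have $\nu$-measure zero, since otherwise averaging would produce an absolutely continuous invariant probability measure. We discard them.

\begin{proof}[Preparations]
Call a Borel set \emph{thin} if every orbit segment of length $n$ visits it $o(n)$ times, uniformly over all segments. Translates and finite unions of thin sets are thin. A weakly wandering set, that is, one with infinitely many pairwise disjoint translates, is thin: if $m$ of these translates have exponents in $[-q,q]$, then a segment of length $n$ makes at most $(n+2q)/m$ visits.

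By the theorem of Hajian and Kakutani \cite{HK}, an invertible nonsingular transformation with no equivalent finite invariant measure has a weakly wandering set of positive measure. This applies to every invariant set of positive $\nu$-measure. By exhaustion, countably many thin sets cover $\nu$-almost all of $X$. So we may choose thin sets $W_k$ with $\nu(W_k)>1-2^{-k}$. Choose also a refining sequence of finite Borel partitions $\mathcal P_k$ that separates the points of $X$.

Next, $S$ is not minimal. Indeed, specification makes $S$ topologically mixing, so minimality of $S$ would imply minimality of all its non-zero powers. But for $\e<\frac12\operatorname{diam}Y$ and $L=L_\e(0)$, specification and compactness give an $S^L$-orbit inside a closed ball of radius $\e$. We can therefore fix a non-empty closed invariant set $Z\neq Y$ and a point $y_*\notin Z$. Put
\[
\rho=\metric(y_*,Z),\qquad\e_k=2^{-k-4}\rho,\qquad\text{so that }\sum_{k\ge0}\e_k=\rho/8.
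\]

Choose $K$ with $L_{\rho/8}(30K)\le K$, and put $A=10K$. A \emph{train} is a finite set of integers, called \emph{pulses}, with consecutive spacings in $\{A,2A,3A\}$. By specification, every train is \emph{realized} by an orbit segment running from its first pulse to its last, in the following sense. The segment is within $\rho/8$ of $y_*$ at each pulse, and within $\rho/8$ of $Z$ at all times at distance at least $K$ from the pulses.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Definition of the map]
We choose integers $N_k$ and sets $M_k$ as in Lemma \ref{markers}. The $M_k$-blocks, which have length $N_k$ or $N_k+1$, are called $k$-blocks. Put $G_k=L_{\e_k}(N_k)$. The first $G_k$ points of a $k$-block form its \emph{gap}, and the others form its \emph{core}. Take $N_0$ with $N_0-G_0\ge4A$.

Let $k\ge1$. The \emph{record} of a $k$-block lists its length, the positions within it of the visits to $W_k$, and the atoms of $\mathcal P_k$ that contain those visits. Since $W_k$ is thin, the number of possible records is $e^{o(N_k)}$ as $N_k\to\infty$. We can therefore encode the records by distinct words of a common length $m_k\geq1$ in the letters $2A$ and $3A$, where $m_k=o(N_k)$.

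Put $r_k=G_k+3N_{k-1}$. The train of a $k$-block has $r_k+1$ spacings $A$, then the $m_k$ spacings of its code word, and then $r_k+1$ further spacings $A$. Place its first pulse at the first point of the core. The interval spanned by the train is the \emph{label} of the block, and the rest of the core is the \emph{body}. The gap and the label have total length at most
\[
R_k=G_k+(2r_k+2+3m_k)A+1=o(N_k).
\]
Fix $N_k$ so large that $R_k+20N_{k-1}\le2^{-k}N_k$. In particular, every body has at least $3N_{k-1}$ points.

Call $x$ \emph{$k$-good} if $x\in W_k$ and the points $T^nx$ with $|n|\le10N_{k-1}$ all lie in the body of one $k$-block. The second condition can fail only if $x\in T^iM_k$ for some $-10N_{k-1}\le i<R_k+10N_{k-1}$. Any $N_k$ consecutive translates of $M_k$ are disjoint. By averaging, we can replace $M_k$ by a translate for which this union has $\nu$-measure at most $2^{-k}$. By the Borel--Cantelli lemma and quasi-invariance, there is an invariant Borel set $X'$ with $\nu(X')=1$ whose points are all $k$-good for large $k$.

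We define Borel maps $\psi_k\colon X\to Y$, with finitely many values, that follow an orbit segment of $S$ along each $k$-block. Along each $0$-block, $\psi_0$ follows the orbit of a chosen point of $Z$. Along each $k$-block with $k\geq1$, we require $\psi_k$ to be within $\e_{k-1}$
\begin{itemize}
\item of a segment realizing the train, on the label; and
\item of $\psi_{k-1}$, on the core of each $(k-1)$-block contained in the body.
\end{itemize}
Specification provides such a segment, because each of these cores is preceded by a gap of length $G_{k-1}$. Only finitely many configurations of requirements occur, and we fix one segment for each.

Suppose that $x$ is $j$-good for all $j>k$, that $|n|\le5N_k$, and that $T^nx$ is in the core of its $k$-block. Then for every $j\ge k$, the point $T^nx$ is in the core of a $j$-block that is contained in the body of a $(j+1)$-block. Hence
\begin{equation}\label{cauchy}
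\metric(\psi_{j+1}(T^nx),\psi_j(T^nx))\le\e_j\qquad(j\ge k).
\end{equation}
It follows that $\Phi=\lim\psi_k$ exists on $X'$. For $x\in X'$ and large $k$, the points $x$ and $Tx$ lie in the same $k$-block, so $\Phi(Tx)=S\Phi(x)$.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Injectivity]
For $x\in X'$, let $D(x)=\{n:\metric(S^n\Phi(x),Z)>\rho/2\}$. A \emph{silence} is an interval of $4A$ integers that is disjoint from $D(x)$. Identify the orbit of $x$ with $\Z$. We claim that, for all large $k$, the following hold for times $|n|\le2N_k$.
\begin{enumerate}[(a)]
\item If $n$ is a pulse of a $k$-label, then $n\in D(x)$. If $n\in D(x)$ lies in a $k$-label, then it is within $K$ of a pulse of that label.
\item If $n$ lies in no $k$-label, then $[n-r_k,n+r_k]$ contains a silence.
\end{enumerate}
For (a), note that by \eqref{cauchy} the map $\Phi$ is within $\rho/8$ of the segment realizing the train. For (b), any $3N_{k-1}$ consecutive points of the body of a $k$-block contain a whole $(k-1)$-block. By induction on $k$, they therefore contain $4A$ consecutive points at which $\metric(\psi_k,Z)\le\sum_{j<k}\e_j$. By \eqref{cauchy}, these points form a silence. A time outside the labels lies in a body or at most $G_k$ steps after the end of one, so (b) follows.

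Now let $x,x'\in X'$ satisfy $\Phi(x)=\Phi(x')$, so that $D(x)=D(x')$. Take $k$ large, and consider the $k$-block of $x$ that contains time $0$. Let $J$ be the interval spanned by the $m_k$ coding spacings of its label, together with one spacing $A$ on each side. The $r_k$-neighbourhood of $J$ lies in this label, and by (a) the label contains no silence. By (b) for $x'$, every time in $J$ lies in a $k$-label of $x'$. Labels are separated by bodies, so $J$ lies in just one of them.

By (a), each pulse of $x$ in $J$ is within $K$ of a pulse of this label of $x'$. Conversely, each pulse of this label that is within $K$ of $J$ is within $K$ of a pulse of $x$ in $J$. Corresponding spacings are multiples of $A=10K$ and differ by at most $2K$, so they are equal. A label has only one maximal run of spacings greater than $A$. Hence the two labels have the same code word.

The code word begins at a fixed distance from the start of its block. So the two blocks have the same record, and the block of $x'$ starts $s_k$ steps after that of $x$, for some $|s_k|\le K$. Since $x\in W_k$, the records show that $x$ and $T^{s_k}x'$ lie in the same atom of $\mathcal P_k$.

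Some value $s$ occurs as $s_k$ infinitely often, and then $x=T^sx'$. Thus $D(x)=D(x)-s$ with $|s|\le K$. Since $D(x)$ is non-empty and has a silence, we conclude that $s=0$ and $x=x'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Berg} K. Berg, Convolution of invariant measures, maximal entropy, \emph{Math. Systems Theory} 3 (1969), 146--150.

\bibitem{Boyle} M. Boyle, The work of Mike Hochman on multidimensional symbolic dynamics and Borel dynamics, arXiv:1810.10622.

\bibitem{Burguet} D. Burguet, Topological and almost Borel universality for systems with the weak specification property, \emph{Ergodic Theory Dynam. Systems} 40 (2020), 2098--2115.

\bibitem{Open} J. Buzzi, N. Chandgotia, M. Foreman, S. Gao, F. Garc\'ia-Ramos, A. Gorodetski, F. Le Ma\^itre, F. Rodr\'iguez-Hertz and M. Sabok, Open questions in descriptive set theory and dynamical systems, arXiv:2305.00248.

\bibitem{CF} J. W. S. Cassels and A. Fr\"ohlich (eds.), \emph{Algebraic Number Theory}, Academic Press, 1967.

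\bibitem{CM} N. Chandgotia and T. Meyerovitch, Borel subsystems and ergodic universality for compact $\Z^d$-systems via specification and beyond, \emph{Proc. Lond. Math. Soc.} 123 (2021), 231--312.

\bibitem{CU} N. Chandgotia and S. Unger, Borel factors and embeddings of systems in subshifts, arXiv:2203.09359.

\bibitem{Dateyama} M. Dateyama, The almost weak specification property for ergodic group automorphisms of abelian groups, \emph{J. Math. Soc. Japan} 42 (1990), 341--351.

\bibitem{DWWZ} T. Downarowicz, B. Weiss, M. Wi\c{e}cek and G. Zhang, Universality of $G$-subshifts with specification, arXiv:2504.13307.

\bibitem{GJKS} S. Gao, S. Jackson, E. Krohne and B. Seward, Forcing constructions and countable Borel equivalence relations, \emph{J. Symb. Log.} 87 (2022), 873--893.

\bibitem{GS} V. S. Grinberg and S. V. Sevast'yanov, Value of the Steinitz constant, \emph{Funct. Anal. Appl.} 14 (1980), 125--126.

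\bibitem{HK} A. Hajian and S. Kakutani, Weakly wandering sets and invariant measures, \emph{Trans. Amer. Math. Soc.} 110 (1964), 136--151.

\bibitem{Halmos} P. R. Halmos, On automorphisms of compact groups, \emph{Bull. Amer. Math. Soc.} 49 (1943), 619--624.

\bibitem{H13} M. Hochman, Isomorphism and embedding of Borel systems on full sets, \emph{Acta Appl. Math.} 126 (2013), 187--201.

\bibitem{H19} M. Hochman, Every Borel automorphism without finite invariant measures admits a two-set generator, \emph{J. Eur. Math. Soc.} 21 (2019), 271--317.

\bibitem{Katznelson} Y. Katznelson, Ergodic automorphisms of $\T^n$ are Bernoulli shifts, \emph{Israel J. Math.} 10 (1971), 186--195.

\bibitem{Kechris} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{Krengel} U. Krengel, Transformations without finite invariant measure have finite strong generators, in \emph{Contributions to Ergodic Theory and Probability}, Lecture Notes in Math. 160, Springer, 1970, 133--157.

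\bibitem{Krieger} W. Krieger, On entropy and generators of measure-preserving transformations, \emph{Trans. Amer. Math. Soc.} 149 (1970), 453--464.

\bibitem{Lind77} D. A. Lind, The structure of skew products with ergodic group automorphisms, \emph{Israel J. Math.} 28 (1977), 205--248.

\bibitem{Lind78} D. A. Lind, Split skew products, a related functional equation, and specification, \emph{Israel J. Math.} 30 (1978), 236--254.

\bibitem{LT} D. A. Lind and J.-P. Thouvenot, Measure-preserving homeomorphisms of the torus represent all finite entropy ergodic transformations, \emph{Math. Systems Theory} 11 (1977/78), 275--282.

\bibitem{LS} E. Lindenstrauss and K. Schmidt, Symbolic representations of nonexpansive group automorphisms, \emph{Israel J. Math.} 149 (2005), 227--266.

\bibitem{MU} A. Marks and S. Unger, Borel circle squaring, \emph{Ann. of Math.} 186 (2017), 581--605.

\bibitem{MT} G. Miles and R. K. Thomas, Generalized torus automorphisms are Bernoullian, in \emph{Studies in Probability and Ergodic Theory}, Academic Press, 1978, 231--249.

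\bibitem{Mis} M. Misiurewicz, Topological conditional entropy, \emph{Studia Math.} 55 (1976), 175--200.

\bibitem{Ornstein} D. Ornstein, Bernoulli shifts with the same entropy are isomorphic, \emph{Adv. Math.} 4 (1970), 337--352.

\bibitem{QS} A. Quas and T. Soo, Ergodic universality of some topological dynamical systems, \emph{Trans. Amer. Math. Soc.} 368 (2016), 4137--4170; arXiv:1208.3501.

\bibitem{Queffelec} M. Queff\'elec, \emph{Substitution Dynamical Systems: Spectral Analysis}, 2nd ed., Lecture Notes in Math. 1294, Springer, 2010.

\bibitem{Slutsky} K. Slutsky, Regular cross sections of Borel flows, \emph{J. Eur. Math. Soc.} 21 (2019), 1985--2050.

\bibitem{Var} V. S. Varadarajan, Groups of automorphisms of Borel spaces, \emph{Trans. Amer. Math. Soc.} 109 (1963), 191--220.

\end{thebibliography}

\end{document}
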